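# Commuting entire functions: a Ritt theorem for the Eremenko–Lyubich class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let f be a transcendental entire function with bounded singular set. We prove that every non-linear entire function commuting with f shares an iterate with f. Up to composition with iterates of f, there are only finitely many such functions. We also prove that any two commuting transcendental entire functions have the same Julia set, unless one of them has an unbounded fast escaping Fatou component.

## 1. Introduction

Fatou, Julia and Ritt [Ri23] showed that commuting rational maps of degree at least two have a common iterate, apart from the power, Chebyshev and Lattès families (see also [Er]). Such maps always have the same Julia set. For transcendental entire functions, both corresponding problems are open [Be, BRS, BR, Ku]:

1. Which entire functions commute with a given one?
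2. Do commuting functions have the same Julia set? (Baker [Ba84])

Write Z(f) for the set of non-constant entire functions commuting with f. Write J(f), I(f) and A(f) for the Julia, escaping and fast escaping sets, and S(f) for the closure of the set of critical and asymptotic values. The Eremenko–Lyubich class 𝓑 consists of the transcendental entire f with S(f) bounded.

### Previous results

On Problem 1:

- Baker determined Z(f) for f = ae^{bz}+c [Ba58], and proved that Z(f) is always countable [Ba62].
- Ng [Ng] determined Z(f) for left-prime functions satisfying further conditions on periodicity and critical points. Other explicit families are surveyed in [Ku].
- Bargmann proved that commuting f and g share an iterate if they have a common repelling fixed point and their Julia set is not ℂ (see the account in [Be]).

On Problem 2, Bergweiler and Hinkkanen [BH] proved J(f) = J(g) when neither function has a fast escaping Fatou component. Benini, Rippon and Stallard [BRS] extended this to the case where neither has a simply connected one. They also suggested that J(f) = J(g) whenever f has a multiply connected Fatou component.

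### New results

The main theorem solves Problem 1 for the whole class 𝓑, in the same form as the rational theorem. It has no hypothesis on growth, factorization or dynamics, and none on g.

**Theorem A.** *Let f ∈ 𝓑.*

1. *If g ∈ Z(f), then either g is an affine map of finite order, or gⁿ = fᵐ for some m, n ≥ 1. In the second case g ∈ 𝓑, J(g) = J(f) and I(g) = I(f).*
2. *There are g₁, …, g_s such that Z(f) = {g_i∘fⁿ : 1 ≤ i ≤ s, n ≥ 0}.*

Part 2 is the analogue of a theorem of Pakovich [Pa] for rational maps.

Both parts fail outside 𝓑, since z + sin z commutes with z + sin z + 2πk for every integer k. Also, g need not have the form afⁿ + b. Following a construction of Ritt, the functions f = (π/2 + cos √z)² and g = (π/2 − cos √z)² lie in 𝓑, commute, and satisfy f∘f = g∘g.

The next theorem holds for all transcendental entire functions. In particular, it removes Bargmann's hypothesis on the Julia set.

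**Theorem B.** *Let f and g be commuting transcendental entire functions. Then either they have a common iterate, or every repelling periodic point of f lies in I(g).*

Call f *semiproper* if, for every R, all components of {|f| < R} are bounded.

**Theorem C.** *Let f and g be commuting transcendental entire functions. Then J(f) = J(g) in each of the following cases:*

1. *f and g are semiproper (for example, both have order less than 1/2);*
2. *neither has an unbounded fast escaping Fatou component;*
3. *f has a multiply connected Fatou component.*

Multiply connected Fatou components are bounded, so part 2 contains the main theorem of [BRS]. Part 3 confirms their suggestion. Unbounded fast escaping components do exist [EGP], so Problem 2 is not settled in full here. Neither is Problem 1 outside 𝓑.

### Method

The starting point is Rempe's idea [Re] that the dynamics of f ∈ 𝓑 near infinity is rigid, because pulling back through logarithmic tracts along prescribed addresses is contracting. He applies this to conjugacies. We apply it to a commuting map, viewed as a non-invertible semiconjugacy from f to itself. In §4, such pullbacks show that g is unbranched over a neighbourhood of infinity. This yields a common periodic point, the ingredient missing from Julia's classical approach.

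In §3 we prove a second rigidity statement for escaping dynamics: the rate of escape has no continuous symmetries. Here the rate of escape replaces the invariant measure used in [Er]. Its construction is inspired by the fast escaping set [BH, RS].

Theorem C is proved in §5. It combines the estimates of §2 with Ritt's theory of polynomial decompositions.

## 2. Preliminaries

Let D(r) = {|z| < r}, with closure D̄(r), and let M(r,φ) denote the maximum modulus. For compact X ⊂ ℂ, let hull X be the union of X and its bounded complementary components. For entire a we have a(hull X) ⊂ hull a(X). In particular, |a| has the same maximum on X and on hull X.

The first lemma is a form of classical estimates of Bohr and Pólya.

**Lemma 1.** *Let φ be holomorphic near Δ = {|z−z₀| ≤ ϱ}, and let w ∉ hull φ(Δ). Then*

$$|\varphi'(z_0)|\le \frac{4|\varphi(z_0)-w|}{\varrho},\qquad |\varphi(z)-\varphi(z_0)|\le 8|\varphi(z_0)-w|\quad\text{for }|z-z_0|\le \varrho/2 .$$

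*Proof.* Join w to ∞ by a simple arc avoiding φ(Δ). Let χ map the unit disc conformally onto the complement of the arc, with χ(0) = φ(z₀). Koebe's quarter theorem gives |χ′(0)| ≤ 4|φ(z₀)−w|. Now apply Schwarz's lemma to χ⁻¹∘φ and Koebe's growth theorem to χ. ∎

Consequently, if a and φ are entire and φ(0) = 0, then

$$\operatorname{hull}\varphi(\bar D(2r))\supset \bar D\big(M(r,\varphi)/8\big),\qquad M(2r,a\circ\varphi)\ge M\big(M(r,\varphi)/8,\,a\big).\tag{1}$$

Let f be transcendental entire, and let p be a fixed point with multiplier λ. If g ∈ Z(f) has local degree d at p, comparing Taylor expansions gives

$$f(g(p))=g(p),\qquad f'(g(p))=\lambda^d.\tag{2}$$

If |λ| > 1, the *Poincaré function* Φ_p is the unique entire function with Φ_p(0) = p, Φ_p′(0) = 1 and f(Φ_p(ζ)) = Φ_p(λζ). If also d = 1, uniqueness gives

$$g(\Phi_p(\zeta))=\Phi_{g(p)}(g'(p)\zeta).\tag{3}$$

Thus g is determined by g(p) and g′(p).

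Call f *normalized* if 0 is a repelling fixed point. Repelling periodic points are dense in J(f) [Ba68], so this can be arranged by passing to an iterate and conjugating by a translation. For normalized f put

$$\lambda=f'(0),\quad \Phi=\Phi_0,\quad M(r)=M(r,\Phi),\quad K(r)=\operatorname{hull}\Phi(\bar D(r)).$$

By (1),

$$\bar D\big(M(r/2)/8\big)\subset K(r)\subset \bar D(M(r)).\tag{4}$$

Part (b) of the next lemma is a variant of a result in [Ba58].

**Lemma 2.** *Let f be transcendental entire and normalized.*

*(a) Φ has infinite order.*

*(b) For each g ∈ Z(f) there is N such that, for all c > 0 and d ≥ 1, we have M(r^d, g) < M(cr, f^N) for all large r.*

*Proof.* (a) For each A > 1, (1) gives M(2|λ|r) ≥ M(M(r)/8, f) ≥ M(r)^A for large r. Hence the order of Φ is at least log A / log(2|λ|).

(b) Choose k with g(Φ(D̄(1))) ⊂ K(|λ|^k). Applying fⁿ gives g(Φ(D̄(|λ|ⁿ))) ⊂ K(|λ|^{n+k}). Therefore M(r, g∘Φ) ≤ M(|λ|^{k+1}r) for r ≥ 1.

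Choose L with |λ|^L ≥ 2|λ|^{k+1}. For large t, write t = M(r)/8. Then

$$M(t,g)\le M(2r,g\circ\Phi)\le M(|\lambda|^Lr)=M(r,f^L\circ\Phi)\le M(8t,f^L).$$

For large r we have M(cr/2, f)/8 > 8r^d. By (1),

$$M(cr,f^{L+1})>M(8r^d,f^L)\ge M(r^d,g).$$

Take N = L+1. ∎

## 3. Rigidity of the rate of escape

**Proposition 3.** *Let f be transcendental entire and normalized. Put*

$$\Sigma=\{g'(0): g\in Z(f),\ g(0)=0\}.$$

*Then Σ generates a subgroup of ℂ∖{0} in which ⟨λ⟩ has finite index. Every g ∈ Z(f) fixing 0 satisfies gⁿ = fᵐ for some n ≥ 1 and m ≥ 0. In particular |g′(0)| ≥ 1.*

*Proof.* By (2), such a g has local degree 1 at 0. By (3), each μ ∈ Σ comes from a unique map g_μ, and g_μ(Φ(ζ)) = Φ(μζ). So Σ is a multiplicative semigroup containing 1 and λ, and g_μ∘g_ν = g_{μν}. Let G be the closure in ℂ∖{0} of the group generated by Σ.

**Step 1: the rate of escape.** Put σ(z) = inf{r > 0 : z ∈ K(r)}. This is finite by (4). Since Φ is open, K(r) lies in the interior of K(r′) for r < r′. Hence σ is upper semicontinuous. From g_μ(K(r)) ⊂ K(|μ|r) we get σ∘g_μ ≤ |μ|σ.

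Define

$$u_\mu(\zeta)=\frac{\sigma(\Phi(\mu\zeta))}{|\mu|},\qquad u=\inf_{\mu\in\Sigma}u_\mu .$$

Then u_{μν} ≤ u_μ, the function u is upper semicontinuous, and

$$0\le u(\zeta)\le\sigma(\Phi(\zeta))\le|\zeta|.$$

We claim:

- (i) u(ζ) depends only on Φ(ζ).
- (ii) max_{|ζ|=r} u(ζ) = r for every r > 0.
- (iii) u(νζ) = |ν|u(ζ) for every ν ∈ G.

Property (i) follows from Φ(μζ) = g_μ(Φ(ζ)).

For (ii), consider the compact sets C_μ = {ζ : |ζ| = r, u_μ(ζ) ≥ r}. By (4), C_μ contains every point of the circle at which |Φ(μζ)| = M(|μ|r), so it is non-empty. Since C_{μν} ⊂ C_μ ∩ C_ν, all these sets have a common point.

For ν ∈ Σ, we have u(νζ) = |ν| inf_μ u_{μν}(ζ) = |ν|u(ζ). So (iii) holds on the group generated by Σ. Upper semicontinuity then gives u(νζ) ≥ |ν|u(ζ) for all ν ∈ G. Applying this also to ν⁻¹ proves (iii).

**Step 2: G is discrete.** Otherwise the closed group G contains a one-parameter subgroup {e^{κs} : s ∈ ℝ} with κ ≠ 0.

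If Re κ = 0, then (ii) and (iii) give u(ζ) = |ζ|. By (i), every fibre of Φ is then bounded. This contradicts Picard's theorem.

So we may assume Re κ = 1. Use the coordinates ζ = e^{κs+iθ}, with s = log|ζ| and θ ∈ ℝ/2πℤ. By (iii),

$$u(\zeta)=|\zeta|\,v(\theta),\qquad\text{where } v(\theta)=u(e^{i\theta}).$$

By (ii), v(θ₀) = 1 for some θ₀. Let Γ be the spiral {θ = θ₀}.

The set Φ(Γ) is uncountable, so it contains a non-critical value that Φ takes at least twice. Thus there are non-critical points ζ₀ ∈ Γ and ζ₁ ≠ ζ₀ with Φ(ζ₀) = Φ(ζ₁). Here ζ₁ ≠ 0, because u(ζ₁) = u(ζ₀) > 0. Let γ be the local biholomorphism with Φ∘γ = Φ and γ(ζ₀) = ζ₁. On a small compact arc Γ₀ ⊂ Γ around ζ₀, property (i) gives

$$|\gamma(\zeta)|\;v\big(\theta(\gamma(\zeta))\big)=|\zeta|.\tag{5}$$

Suppose θ∘γ is constant on Γ₀. Then |γ(ζ)|/|ζ| is constant there by (5), so γ(ζ) = cζ on Γ₀ for some c. Hence Φ(cζ) ≡ Φ(ζ). Since Φ′(0) = 1, this forces c = 1, contradicting ζ₁ ≠ ζ₀.

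Therefore θ(γ(Γ₀)) contains an open interval Θ, and by (5) we have v ≥ ε > 0 on Θ. For ζ in the spiral sector {θ ∈ Θ}, it follows that σ(Φ(ζ)) ≥ ε|ζ|. So Φ(ζ) ∉ K(ε|ζ|/2), and (4) gives

$$|\Phi(\zeta)|\ge M(\varepsilon|\zeta|/4)/8 .\tag{6}$$

Thus log|Φ(e^w)| is a positive harmonic function on a half-strip {w = κs+iθ : s > s₀, θ ∈ Θ}. By Harnack's inequality it is O(e^{Cs}) on the middle line, for some C. Now (6) gives log M(r) = O(r^C), contradicting Lemma 2(a).

**Step 3: conclusion.** The group G/⟨λ⟩ is a discrete subgroup of the compact torus (ℂ∖{0})/⟨λ⟩, so it is finite. Hence each μ ∈ Σ satisfies μⁿ = λᵐ for some n ≥ 1 and m ∈ ℤ. If m < 0, then g_μⁿ∘f^{|m|} = id, which is impossible because f is not injective. So m ≥ 0 and g_μⁿ = fᵐ. ∎

**Corollary 4.** *Let f be transcendental entire and g ∈ Z(f). Suppose the g-orbit of some repelling periodic point of f does not tend to ∞. Then gⁿ = fᵐ for some n ≥ 1 and m ≥ 0.*

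*Proof.* By (2), the orbit consists of repelling fixed points of a single iterate f^k. These have no finite accumulation point. So the orbit contains a point fixed by some g^l. Translate this point to 0 and apply Proposition 3 to f^k and g^l. ∎

If g is transcendental, then m ≠ 0. This proves **Theorem B**.

## 4. Pulling back through a tract

Let f ∈ 𝓑 be normalized, choose R with S(f) ⊂ D(R), and put H = {Re w > log R}. Each component T of {|f| > R}, called a *tract*, omits 0 and admits a conformal isomorphism φ: H → T with f∘φ = exp.

A branch of log φ is univalent, and its image contains no disc of radius greater than π. Koebe's theorem gives the expansion estimate of Eremenko and Lyubich [EL]:

$$\left|\frac{\varphi'(w)}{\varphi(w)}\right|\le\frac{4\pi}{\operatorname{Re}w-\log R}.\tag{7}$$

A fixed point p with |p| > R can be written as p = φ(w) = e^w for some tract. Then f′(p) = φ(w)/φ′(w), so |f′(p)| ≥ log(|p|/R)/(4π). Hence

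$$f\text{ has only finitely many fixed points with any given multiplier.}\tag{8}$$

**Proposition 5.** *If f ∈ 𝓑 and g ∈ Z(f), then the set of critical values of g is bounded.*

*Proof.* Iterates of f belong to 𝓑. By Lemma 2(b), we may therefore assume that f is normalized and that, for all c > 0 and d ≥ 1,

$$M(r^d,g)<M(cr,f)\quad\text{for all large } r.\tag{9}$$

Fix a tract and its map φ, and put U = g∘φ. Then f∘U = g∘exp on H.

**Step 1: U has no period 2πid with d a positive integer.** Suppose it has. Then U(w) = ψ(e^{w/d}), where ψ is holomorphic on {|z| > R^{1/d}} and

$$f(\psi(z))=g(z^d).\tag{10}$$

Fix r₀ > R^{1/d}. For large r, (9) and (10) show that |f| < M(r,f) on the hull of ψ({r₀ ≤ |z| ≤ r}). So this hull omits some point w_r with |w_r| = r.

Lemma 1, applied to discs with centre z and radius |z|/2, gives

$$\left|\frac{\psi'(z)}{\psi(z)-w_r}\right|\le \frac 8{|z|}\qquad(2r_0\le|z|\le r/2).$$

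Integrating radially, we get |ψ| = O(r⁹) on |z| = r/2. So ψ does not have an essential singularity at ∞. It is unbounded by (10), so it has a pole there.

Hence there is c > 0 such that, for large r, the curve ψ({|z| = r}) winds around every point of D̄(cr). By (10), M(cr,f) ≤ M(r^d,g). This contradicts (9).

**Step 2: most preimages have large image under g.** Put R₁ = max(R, M(eR,g)). By compactness there is an integer ν such that f takes each value at most ν times in D̄(R₁), counting multiplicity. We claim that, for every w ∈ H,

$$|U(w+2\pi i j)|\le R_1\quad\text{for at most }\nu\text{ integers } j.\tag{11}$$

By Step 1, the germs at w of the functions U_j = U(· + 2πij) are pairwise distinct. They all solve f∘U_j = g∘exp.

Let x be a solution of f(x) = g(e^w) of multiplicity m. In a local coordinate χ at x we have f = f(x) + χᵐ. If U_j(w) = x, the equation determines (χ∘U_j)ᵐ. So at most m of the germs take the value x at w. Summing over x ∈ D̄(R₁) proves (11).

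**Step 3: pulling back critical points.** Let

$$X=\{z: g'(z)=0,\ |g(z)|>R_1\}.$$

We show that X is empty. If z ∈ X, then |z| > eR. Using the principal logarithm, define the distinct points

$$z_j=\varphi(\operatorname{Log}z+2\pi i j),\qquad 0\le j\le\nu+1 .$$

They satisfy f(z_j) = z, and so

$$f'(g(z_j))\,g'(z_j)=g'(z)\,f'(z_j)=0.$$

The value f(g(z_j)) = g(z) has modulus greater than R, so it is not a critical value of f. Hence g′(z_j) = 0. By (11), at least two of the z_j belong to X.

Integrate (7) horizontally, starting from the compact segment {Re w = log R + 1, |Im w| ≤ 2π(ν+2)}. This gives

$$|z_j|\le C\,\big(\log(|z|/R)\big)^{4\pi},$$

with C independent of z. So for all large L, |z| ≤ L implies |z_j| ≤ L.

Thus every point of the finite set X_L = X ∩ D̄(L) has at least two f-preimages in X_L. This gives #X_L ≥ 2·#X_L, so X_L is empty for all large L. ∎

### Proof of Theorem A

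After conjugating by a translation, some iterate F = f^k is normalized. Put λ = F′(0).

**Part 1.** Let g ∈ Z(f). The points p_j = g^j(0) are fixed by F. Suppose that p_j → ∞. Then g′(p_j) ≠ 0 for large j, by Proposition 5. By (2), the multipliers F′(p_j) are eventually constant. This contradicts (8).

So Corollary 4 gives gⁿ = Fᵐ with n ≥ 1 and m ≥ 0. If m = 0, then g is injective, hence affine of finite order. If m ≥ 1, then g is transcendental and has the same Julia and escaping sets as f.

In that case we also have S(g) ⊂ S(gⁿ), so g ∈ 𝓑. To check the inclusion, take a disc Δ disjoint from S(gⁿ), a component V of g⁻¹(Δ), and a component W of the preimage of V under g^{n−1}. Then gⁿ: W → Δ has an inverse τ. By the identity theorem, g^{n−1}∘τ is inverse to g: V → Δ.

**Part 2.** Let P be the set of fixed points of F with multiplier λ. It is finite by (8). Every g ∈ Z(f) satisfies some relation gⁿ = Fᵐ, so g′ ≠ 0 on P. By (2), g(P) ⊂ P. It therefore suffices to treat each non-empty set

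$$Z_q=\{g\in Z(f):g(0)=q\},\qquad q\in P.$$

There is h ∈ Z(f) with h(q) = 0: take h = g^{n−1} for some g ∈ Z_q with gⁿ = Fᵐ. By (3), the map g ↦ (h∘g)′(0) is injective on Z_q. It turns composition with F into multiplication by λ.

By Proposition 3, applied to F, its image lies in finitely many cosets of ⟨λ⟩ and in {|μ| ≥ 1}. In each coset that it meets, take the element of the image with least modulus. The corresponding finitely many maps, composed with the iterates of F, give all of Z_q. ∎

## 5. Equality of Julia sets

We use the following consequence of Engstrom's theorem [En] and Ritt's second theorem [Ri22].

> **(R)** If non-constant polynomials satisfy A∘P = B∘Q, then P = P₁∘W and Q = Q₁∘W for polynomials P₁, Q₁, W with deg P₁ and deg Q₁ coprime. Up to composition with affine maps on both sides, one of P₁, Q₁ is a power zⁿ or a Chebyshev polynomial. In particular, it has at most two finite critical values.

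**Lemma 6.** *Let f and g be commuting semiproper entire functions. Then there is an integer b such that either #g(f⁻¹(x)) ≤ b for all x, or #f(g⁻¹(x)) ≤ b for all x.*

*Proof.* The function E = f∘g is semiproper. Consider radii R > |E(0)| such that the circle of radius R contains no critical value of E, f or g. Define:

- D_R, the component of {|E| < R} containing 0;
- D′_R, the component of {|g| < R} containing f(0);
- D″_R, the component of {|f| < R} containing g(0).

These are Jordan domains with analytic boundary, and the D_R increase to ℂ. We have two factorizations of E into proper maps:

$$D_R\xrightarrow{f}D_R'\xrightarrow{g}D(R),\qquad D_R\xrightarrow{g}D_R''\xrightarrow{f}D(R).$$

Identify the boundaries of D_R, D′_R, D″_R and D(R) with the unit circle, using appropriate roots of E/R, g/R, f/R and z/R. In these coordinates each of the four maps has the form ζ ↦ ωζ^k on the boundary. Glue a copy of {|ζ| > 1} ∪ {∞} to each domain, and extend the maps by these formulas. After uniformizing the four spheres, we obtain a commutative square of polynomials.

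Let P and Q be the extensions of f|D_R and g|D_R, and decompose them as in (R). All finite critical points of P lie in D_R. After interchanging f and g if necessary, P₁ has at most two finite critical values for an unbounded set of radii. We consider only these radii.

Since the degrees are coprime, ℂ(P₁,Q₁) = ℂ(z). So the map (P₁,Q₁) is injective outside a finite set. The local degree of W at z ∈ D_R therefore equals the generic multiplicity m(z) of the map (f,g) near z, which does not depend on R. Hence the set of finite critical values of P₁ is

$$V_R=\{f(z):z\in D_R,\ \deg_z f>m(z)\}.$$

These sets increase with R and have at most two elements. So there is R₀ with V_R = V_{R₀} ⊂ D′_{R₀} for all R ≥ R₀.

Fix R ≥ R₀. The Jordan domain D′_{R₀} contains all finite critical values of P₁, so P₁⁻¹(D′_{R₀}) is connected. Since D_{R₀} is a component of P⁻¹(D′_{R₀}), the polynomial W maps it onto P₁⁻¹(D′_{R₀}). It follows that deg P₁ ≤ b, where b = deg(f|D_{R₀}).

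For every x ∈ D′_R, the set g(f⁻¹(x) ∩ D_R) is contained in Q₁(P₁⁻¹(x)), so it has at most b elements. Let R → ∞. ∎

### Proof of Theorem C

In parts 1 and 2 it suffices, by symmetry, to show J(g) ⊂ J(f). If g maps the Fatou set of f into itself, this follows from Montel's theorem.

So suppose that U is a Fatou component of f and that g(U) meets J(f). As g(U) is open, there is z₀ ∈ U such that x = g(z₀) is a repelling periodic point of f. Let k be its period. We derive a contradiction.

**Part 1.** By Lemma 2(b), after passing to an iterate of f and translating, we may assume (9). Let T denote the Nevanlinna characteristic. For every d, convexity of log M(r,g) in log r gives

$$T(r,f)\ge\tfrac13\log M(r/2,f)\ge\tfrac13\log M(r^d,g)\ge \tfrac d3\,T(r,g)-O(1).$$

Hence T(r,g) = o(T(r,f)).

Suppose the first alternative of Lemma 6 holds. Then the zeros and 1-points of f lie in at most 2b fibres of g. The second main theorem gives T(r,f) = O(T(r,g)) outside a set of finite measure, which is false.

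So f(g⁻¹(x)) is finite. All the points f^{kn}(z₀) lie in g⁻¹(x), so z₀ is preperiodic under f. The map g sends the cycle on which z₀ lands to the repelling cycle of x. By (2), the former cycle is also repelling. Thus z₀ ∈ J(f), a contradiction.

Functions of order less than 1/2 are semiproper, because their minimum modulus is unbounded by Wiman's theorem.

**Part 2.** Choose R₀ with M(r,f) > r for r ≥ R₀, and put R_{n+1} = M(R_n,f). Then A(f) is the union over l ≥ 0 of the closed sets

$$A_l=\bigcap_{n\ge0}\{z:|f^{n+l}(z)|\ge R_n\}.$$

The sets in this intersection decrease with n. We use two known facts:

- J(f) lies in the closure of A(f), and g⁻¹(A(f)) ⊂ A(f) [BH, Lemma 3 and Theorem 5].
- If a Fatou component meets A(f), its closure lies in some A_l [RS, Theorem 1.2].

Together they show that the closure of U lies in some A_l. By hypothesis, U is then bounded.

*Claim. If a ∈ Z(f) is transcendental, then a(J(f) ∩ A_l) ⊂ A_l.*

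Let z ∈ J(f) ∩ A_l and ε > 0. Choose a periodic point q of f with |q−z| ≤ ε. Let Δ be the closed disc with centre q and radius 2ε.

The orbit of q is bounded and |f^{n+l}(z)| ≥ R_n. By Lemma 1, hull f^{n+l}(Δ) ⊃ D̄(R_n/9) for large n. Therefore, for large n,

$$\max_\Delta|f^{n+l}\circ a|=\max_\Delta|a\circ f^{n+l}|\ge M(R_n/9,a)\ge R_n .$$

By compactness, a(Δ) meets A_l. Letting ε → 0 proves the claim.

Apply the claim to g and g∘g, and put X_n = f^{n+l}(g(∂U)). On X_n we have |f| ≥ R_{n+1} and |g| ≥ R_n.

Since U is bounded, hull X_n contains f^{n+l}(g(U)), and g(U) is a neighbourhood of x. Apply (4) to the Poincaré function of f^k at x. It shows that hull X_n contains any given disc once n+l is a sufficiently large multiple of k.

Now let Ω be a component of {|f| < R} or of {|g| < R}. For suitable large n, it meets hull X_n but not X_n. So Ω is bounded. Thus f and g are semiproper, and the argument of part 1 gives a contradiction.

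**Part 3.** By the final corollary of [BRS], g also has a multiply connected Fatou component. If h has such a component V, then the sets hⁿ(V) tend to ∞ and eventually surround every given disc [Ba84]. So h is semiproper. Part 1 now applies to f and g. ∎

## References

- [Ba58] I. N. Baker, Zusammensetzungen ganzer Funktionen, *Math. Z.* 69 (1958).
- [Ba62] I. N. Baker, Permutable entire functions, *Math. Z.* 79 (1962).
- [Ba68] I. N. Baker, Repulsive fixpoints of entire functions, *Math. Z.* 104 (1968).
- [Ba84] I. N. Baker, Wandering domains in the iteration of entire functions, *Proc. London Math. Soc.* 49 (1984).
- [BRS] A. M. Benini, P. J. Rippon, G. M. Stallard, Permutable entire functions and multiply connected wandering domains, *Adv. Math.* 287 (2016); arXiv:1503.08112.
- [Be] W. Bergweiler, Permutable entire functions satisfying algebraic differential equations, arXiv:math/0511117.
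- [BH] W. Bergweiler, A. Hinkkanen, On semiconjugation of entire functions, *Math. Proc. Cambridge Philos. Soc.* 126 (1999).
- [BR] W. Bergweiler, L. Rempe, The escaping set in transcendental dynamics, arXiv:2507.11370.
- [En] H. T. Engstrom, Polynomial substitutions, *Amer. J. Math.* 63 (1941).
- [Er] A. Eremenko, On some functional equations connected with iteration of rational functions, *Leningrad Math. J.* 1 (1990).
- [EL] A. Eremenko, M. Lyubich, Dynamical properties of some classes of entire functions, *Ann. Inst. Fourier* 42 (1992).
- [EGP] V. Evdoridou, A. Glücksam, L. Pardo-Simón, Unbounded fast escaping wandering domains, *Adv. Math.* 417 (2023).
- [Ku] D. Kumar, A survey on permutable transcendental entire functions and their dynamics, arXiv:2607.25882.
- [Ng] T. W. Ng, Permutable entire functions and their Julia sets, *Math. Proc. Cambridge Philos. Soc.* 131 (2001).
- [Pa] F. Pakovich, Commuting rational functions revisited, *Ergodic Theory Dynam. Systems* 41 (2021).
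- [Re] L. Rempe, Rigidity of escaping dynamics for transcendental entire functions, *Acta Math.* 203 (2009); arXiv:math/0605058.
- [RS] P. J. Rippon, G. M. Stallard, Fast escaping points of entire functions, *Proc. London Math. Soc.* 105 (2012).
- [Ri22] J. F. Ritt, Prime and composite polynomials, *Trans. Amer. Math. Soc.* 23 (1922).
- [Ri23] J. F. Ritt, Permutable rational functions, *Trans. Amer. Math. Soc.* 25 (1923).
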